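\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{rem}[thm]{Remark}
\newtheorem{thmA}{Theorem}
\renewcommand{\thethmA}{\Alph{thmA}}

\def\QQ{\mathbb{Q}}\def\ZZ{\mathbb{Z}}\def\FF{\mathbb{F}}\def\TT{\mathbb{T}}
\def\q{\mathfrak{q}}\def\p{\mathfrak{p}}\def\m{\mathfrak{m}}\def\g{\mathfrak{g}}
\def\rhob{\bar\rho}\def\calC{\mathcal{C}}
\DeclareMathOperator{\GL}{GL}\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\ad}{ad}\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Spec}{Spec}\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\ob}{ob}\DeclareMathOperator{\inv}{inv}
\DeclareMathOperator{\diag}{diag}\DeclareMathOperator{\Frob}{Frob}

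\begin{document}

\title{Irreducibility of Galois deformation rings after increasing the ramification}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\rhob$ be an $n$-dimensional mod $p$ representation, with big image, of the Galois group of a number field. We study the components that are added to its deformation space when ramification is allowed at a level raising prime. Outside a set of primes of density zero, we prove that all of them have the dimension predicted by Mazur's dimension conjecture. If this dimension is at least $3$ and the initial space is generically smooth of the same dimension, we prove that there is exactly one new component for each sufficiently regular choice of local components, and that it is normal. As an application, the $\ell$-new big Hecke algebra of an odd $2$-dimensional $\rhob$ is a normal domain for almost all level raising primes $\ell$, under big image and local hypotheses only. We also prove an analogue for the pseudo-deformation rings of unobstructed reducible representations.
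\end{abstract}

\maketitle

\section{Introduction}

Boston \cite{Bos} and B\"ockle \cite{Bo} described how the deformation ring of a $2$-dimensional Galois representation changes when one more prime is allowed to ramify. Deo \cite{D} obtained such descriptions for pseudo-deformation rings. In the basic case one adds a variable $w$ and a relation $wF=0$, and the old relations change by unspecified multiples of $w$. The old deformation space is the locus $w=0$. About the new locus $F=0$ these presentations say little, since they do not determine its equations. The purpose of this article is to determine its dimension and its irreducible components for almost all primes.

We fix a number field $K$, a prime $p$, and a finite set $S$ of places containing those above $p$ and $\infty$. Put $G=G_{K,S}$. Let $\FF$ be a finite field of characteristic $p$ and $W=W(\FF)$. Let $\rhob:G\to\GL_n(\FF)$ be a representation with $n\ge2$, and let $\psi:G\to W^\times$ lift $\det\rhob$. Lifts of $\rhob$ have determinant $\psi$ unless we say otherwise, and $R_S$ is the universal deformation ring. Our big image hypothesis is
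\begin{equation}\tag{H}
p\ge7,\qquad p\nmid n,\qquad \rhob(G)\supset\SL_n(\FF),\qquad [K(\ad\rhob,\zeta_p):K(\ad\rhob)]\ge3 .
\end{equation}
The last condition is automatic if $K=\QQ$ and $n=2$.

A \emph{Steinberg prime} is a prime $\q\notin S$ together with two distinct simple eigenvalues $\alpha,\beta\in\FF$ of $\rhob(\Frob_\q)$ such that $\alpha=(N\q)\beta$. It is \emph{nice} if $N\q$ is a simple eigenvalue of $\ad\rhob(\Frob_\q)$. For $n=2$, the nice primes are the level raising primes with $N\q\not\equiv\pm1\pmod p$. These are Chebotarev conditions (see Remark~\ref{exist}). Throughout, \emph{almost all} means outside a set of primes of natural density zero.

\subsection{The dimension of the new components}

\subsubsection{\bf Motivation}
The dimension conjecture, which goes back to Mazur (\cite[\S1.10]{M}, \cite[Lecture 4]{Go}), predicts that $R_S$ has Krull dimension
$$d_0:=1+\dim H^1(G,\ad^0\rhob)-\dim H^2(G,\ad^0\rhob)=1+(n^2-1)[K:\QQ]-\sum_{v\mid\infty}\dim H^0(K_v,\ad^0\rhob).$$
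It is a non-abelian analogue of Leopoldt's conjecture. The general results towards it, such as \cite{Bo4} and \cite{Al}, rest on modularity lifting theorems. So they need oddness and a totally real or CM base field.

\subsubsection{\bf Main results}
\begin{thmA}\label{A}
Assume {\rm(H)}. For almost all nice primes $\q$, every irreducible component of $\Spec R_{S\cup\{\q\}}$ which is not contained in $\Spec R_S$ has dimension $d_0$. If $d_0\ge2$, then $R_{S\cup\{\q\}}$ is smooth over $W$ at the generic point of each such component.
\end{thmA}

\begin{rem}
Nothing is assumed about $K$, about the parity of $\rhob$, or about the dimension of $R_S$. Theorem~\ref{main} gives a version with arbitrary local conditions, and Corollary~\ref{finite} deduces a finiteness statement for $p$-adic lifts.
\end{rem}

\subsection{The number of new components}

\subsubsection{\bf Motivation}
The components of the local deformation rings at $p$ were determined by B\"ockle, Iyengar and Pa\v sk\=unas \cite{BIP}. The global question is whether two deformations which lie on the same local components must lie on the same global component. For modular forms, it asks whether congruent newforms with the same local types belong to a single irreducible $p$-adic family. Big $R=\TT$ theorems (\cite{GM}, \cite{Bo4}, \cite{Al}, and \cite{D2}, \cite{Z} in the reducible case) produce modular points on components, but do not bound the number of components.

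The positive answers known to us come from computing the ring. This can be done for unobstructed problems \cite{We}. It can also be done after killing the dual Selmer group with specially chosen Steinberg primes, following Ramakrishna \cite{Ra}. But one Steinberg prime lowers the dimension of the tangent space by at most one. If that dimension exceeds the expected one by two or more, then the new ring is not formally smooth for any prime. We show that it is nevertheless almost always a normal domain.

\subsubsection{\bf Main results}
Let $\Lambda$ be a local condition, that is, a conjugation-stable quotient of the completed tensor product $\Lambda^{\rm univ}$ of the lifting rings at the places in $S$. It defines a quotient $R_\Lambda$ of $R_S$, whose expected dimension is
$$d(\Lambda)=\dim\Lambda-|S|(n^2-1).$$
Let $R^\q_\Lambda$ be the ring obtained by imposing $\Lambda$ at $S$ and the Steinberg condition at $\q$.

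We call a ring \emph{good} if it is Cohen--Macaulay and is smooth over $W$ outside a closed set of codimension at least $2$ (see \S\ref{smoothsec}). A good ring is a $W$-flat normal domain with reduced special fibre.

\begin{thmA}\label{B}
Assume {\rm(H)}. Let $\Lambda$ be a good local condition with $d=d(\Lambda)\ge3$.
\begin{enumerate}
\item Suppose that $R_\Lambda$ has dimension $d$ and is generically smooth over $W$. Then, for almost all Steinberg primes $\q$, the ring $R^\q_\Lambda$ is good of dimension $d$ and its universal deformation is ramified at $\q$.
\item Without any hypothesis on $R_\Lambda$, let $r\ge\dim R_\Lambda-d+2$. For almost all $\q_1$, for almost all $\q_2$, \dots, for almost all $\q_r$, the ring obtained by adding the Steinberg condition at $\q_1,\dots,\q_r$ is good of dimension $d$.
\end{enumerate}
These rings are complete intersections if $\Lambda$ is one.
\end{thmA}

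\begin{rem}
Formally smooth conditions are good, and so are the unrestricted conditions above $p$. We have $d_0\ge3$ unless $K$ is totally real and every complex conjugation acts by a scalar.
\end{rem}

For modular $\rhob$, the hypothesis of part (1) is known. This leads to the following answer to the question above.

\begin{thmA}\label{C}
Suppose that $K$ is totally real, $n=2$, {\rm(H)} holds, and $\rhob$ arises from a Hilbert cusp form of regular weight. Suppose that $H^0(K_v,\ad\rhob(1))=0$ for $v\mid p$, and that $Nv\not\equiv\pm1\pmod p$ for the other finite $v\in S$. Then, for almost all nice primes $\q$, restriction to the decomposition groups gives a bijection
$$\{\text{components of }\Spec R_{S\cup\{\q\}}\text{ not contained in }\Spec R_S\}\longrightarrow\{\text{components of }\Spec\Lambda^{\rm univ}\}.$$
Each component on the left is a normal complete intersection of dimension $1+2[K:\QQ]$ with reduced special fibre.
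\end{thmA}

In particular, if $K=\QQ$ and $S=\{p,\infty\}$, then the $\ell$-new big Hecke algebra of $\rhob$ is a normal domain for almost all nice primes $\ell$ (Corollary~\ref{hecke}). There is no condition on any global cohomology group.

Finally, we treat the setting of \cite{D}. Let $p$ be odd with $p\nmid N\phi(N)$, let $\rhob_0=\chi_1\oplus\chi_2:G_{\QQ,Np}\to\GL_2(\FF)$ be odd, and put $\chi=\chi_1\chi_2^{-1}$. Suppose that $\rhob_0$ is unobstructed, which means that $H^1(G_{\QQ,Np},\chi^{\pm1})$ are both $1$-dimensional. Let $\mathcal R^{{\rm pd},\ell}_{\rhob_0}$ be the pseudo-deformation ring for $G_{\QQ,N\ell p}$, with no condition on the determinant. Let $\omega$ be the mod $p$ cyclotomic character.

\begin{thmA}\label{Dthm}
For almost all primes $\ell$ such that $p\nmid\ell^2-1$ and $\chi|_{G_{\QQ_\ell}}=\omega^{\pm1}$, we have
$$\mathcal R^{{\rm pd},\ell}_{\rhob_0}\simeq W[[X_1,X_2,X_3,X_4]]/(X_4f),$$
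where $X_4\nmid f$ and $W[[X_1,X_2,X_3,X_4]]/(f)$ is good. So there are exactly two irreducible components, and both are normal.
\end{thmA}

\begin{rem}
The shape of this presentation is due to Deo, who also determined $f$ when $p^2\nmid\ell^{p-1}-1$ \cite[Corollary 4.9, Theorem 4.10]{D}. The new part is the assertion about $f$ for the remaining primes.
\end{rem}

\begin{rem}
We do not prove that the exceptional sets of primes are finite. Our method also does not give irreducibility when $d=2$, which is the case of Hida families over $\QQ$.
\end{rem}

\subsection{Outline of the proof of main results}
Write $R_\Lambda=A/(f_1,\dots,f_h)$, where $A$ is as smooth as $\Lambda$ is. The Steinberg ring is a quotient of
$$A[[w]]/(F,\ f_1-w\tilde g_1,\ \dots,\ f_h-w\tilde g_h).$$
We have no control over the higher coefficients of the series $F$ and $\tilde g_i$. However, global duality expresses their constant terms through a Frobenius element at $\q$ in the fixed group $G$. We show that these constant terms are equidistributed for Haar measure.

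So we need a Bertini theorem in which the constant terms are random and all other coefficients are arbitrary. Where $w\ne0$, being singular is a condition of known codimension on the first derivatives of the equations. The closure of this condition meets $w=0$ in a set of at least the same codimension, and there only the constant terms are involved. Random constant terms make this intersection as small as possible. Krull's principal ideal theorem then bounds the singular locus, and Serre's criterion gives normality. A normal local ring is a domain.

Several ingredients come from earlier work. The Steinberg condition, and the use of values of dual Selmer classes at Frobenius elements, are due to Ramakrishna \cite{Ra}. They were used modulo higher powers of $p$ in \cite{KR} and \cite{KLR}, and with a view to dimension questions in \cite{FKR}. The variation of fixed weight Steinberg rings with the prime is considered in \cite{BGKK}. Presentations over local lifting rings are due to B\"ockle \cite{Bo} and Kisin \cite{Ki}. Local Bertini theorems go back to Flenner \cite{Fl} (see \cite{OS} for mixed characteristic), and the use of $p$-th powers in Lemma~\ref{jets} is taken from Poonen \cite{P}.

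\subsection{Wayfinding}
Section~\ref{prelim} contains background on smooth loci, local conditions and images of deformations. The Bertini theorems are proved in \S\ref{bertini}. Theorems~\ref{A}, \ref{B} and \ref{Dthm} are proved in \S\ref{ram}. Theorem~\ref{C} and its consequence for Hecke algebras are in \S\ref{heckesec}.

\subsection{Notations and conventions}
Representations and cohomology groups are continuous. The $p$-adic cyclotomic character is $\epsilon$, and Frobenius elements are arithmetic. We fix an isomorphism $\mu_{p^\infty}\simeq\QQ_p/\ZZ_p$ of groups.

Let $\calC$ be the category of complete Noetherian local $W$-algebras with residue field $\FF$. For $A\in\calC$ and an ideal $\mathfrak a\subset\m_A$, put $\Gamma(\mathfrak a)=\ker(\SL_n(A)\to\SL_n(A/\mathfrak a))$. Compact groups and their cosets carry the Haar probability measure. A property holds for \emph{generic} elements if it holds on an open set of full measure. Such sets are preserved by continuous surjective homomorphisms of profinite groups. The empty set has dimension $-\infty$.

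\section{Preliminaries}\label{prelim}

\subsection{Smooth loci}\label{smoothsec}
For $A\in\calC$, let $\Omega_A$ be the module of continuous differentials over $W$. For $\p\in\Spec A$ and $e\in\ZZ$, put
$$r_A(\p)=\dim_{\kappa(\p)}\Omega_A\otimes\kappa(\p),\qquad \Sing_e(A)=\{\p: r_A(\p)\ge e\}.$$
The set $\Sing_e(A)$ is closed, and it is all of $\Spec A$ if $e\le0$. For a quotient $B$ of $A$ and for $w\in\m_A$, we have
\begin{equation}\label{easy}
\Sing_e(B)\subset\Sing_e(A),\qquad \Sing_e(A)\cap V(w)\subset\Sing_{e-1}(A/(w)).
\end{equation}
We say that $A$ is \emph{smooth} at $\p$ if some irreducible component through $\p$ has dimension $r_A(\p)+1$. So $A$ is good if it is Cohen--Macaulay and $\dim\Sing_e(A)\le e-2$ for $e=\dim A$.

\begin{lem}\label{jac}
Let $A$ be a quotient of $P=W[[t_1,\dots,t_s]]$, let $\p\in\Spec A$, and put $r=r_A(\p)$.
\begin{enumerate}
\item Every component through $\p$ has dimension at most $r+1$. In particular, $\p$ has height at least $s-r$ in $P$.
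\item If $A$ is smooth at $\p$, then $A_\p$ is regular of characteristic $0$, and $A_\p/(p)$ is regular or zero.
\item $A$ is smooth at $\p$ if $A_\p$ is a field of characteristic $0$. The same holds if $p\in\p$, $A_\p$ is $W$-flat and $A_\p/(p)$ is regular.
\end{enumerate}
\end{lem}
\begin{proof}
The kernel of $P\to A$ contains $s-r$ elements whose differentials are independent at $\p$. Together with $p$, if $p\in\p$, they are part of a regular system of parameters of $P_\p$. So they generate a prime ideal of height $s-r$ in $P_\p$, which gives (1). In the case of (2), this prime must be the whole kernel of $P_\p\to A_\p$.

The first case of (3) holds because $A/\p$ is finite and generically separable over a power series ring over $W$. The second is Nagata's Jacobian criterion \cite[Theorem 30.10]{Mat} over the perfect field $\FF$.
\end{proof}

By Lemma~\ref{jac}(2) and Serre's criteria, a good ring is normal and $W$-flat, with reduced special fibre. Being local, it is a domain. A completed tensor product of good rings is good. Indeed, it is Cohen--Macaulay and flat over each factor, and it is smooth wherever both factors are.

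\subsection{Local conditions}
For $v\in S$, let $R_v$ be the lifting ring of $\rhob|_{G_{K_v}}$ with determinant $\psi$. It is reduced, $W$-flat and equidimensional, with the following further properties.
\begin{enumerate}
\item For $v\mid p$, it is a complete intersection of dimension $1+(n^2-1)(1+[K_v:\QQ_p])$ with normal special fibre \cite[Theorem 1.5]{BIP}. So it is good, by Lemma~\ref{jac}(3).
\item For finite $v\nmid p$, it has dimension $n^2$ \cite[Theorem 2.5]{Sh}. (The determinant can be split off because $p\nmid n$.)
\item For $v\mid\infty$, it is formally smooth of dimension $n^2-\dim H^0(K_v,\ad^0\rhob)$.
\end{enumerate}
Put $\Lambda^{\rm univ}=\widehat\bigotimes_{v\in S}R_v$ and $\nu=|S|(n^2-1)$. A \emph{local condition} is a non-zero quotient $\Lambda$ of $\Lambda^{\rm univ}$ whose points are stable under conjugating each local lift separately by a matrix congruent to $1$. We have $d(\Lambda)=\dim\Lambda-\nu$ and $d(\Lambda^{\rm univ})=d_0$.

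\subsection{The Steinberg condition}\label{stsec}
This subsection only needs $p$ to be odd. Let $\bar\Phi\in\GL_n(\FF)$ have distinct simple eigenvalues $\alpha,\beta\in\FF$. By Hensel's lemma, a lift $\Phi\in\GL_n(A)$ has eigenvalues $\tilde\alpha,\tilde\beta$ lifting them, with rank one projectors $e_\alpha,e_\beta$. Put
$$\lambda(\Phi)=\tilde\alpha/\tilde\beta,\qquad E(\Phi)=e_\alpha E_0e_\beta,$$
where $E_0\in M_n(W)$ is fixed so that $E(\bar\Phi)\ne0$. Then $E=E(\Phi)$ has trace $0$, $E^2=0$, and $\Phi E\Phi^{-1}=\lambda(\Phi)E$.

The group $1+\m_A$ acts on the lifts with a given determinant: an element $a$ multiplies $\tilde\alpha$ by $a$ and $\tilde\beta$ by $a^{-1}$, and leaves the projectors and the complementary block unchanged. This multiplies $\lambda$ by $a^2$.

\begin{lem}\label{haar}
Let $\mathfrak a\subset\m_A$ be an ideal. The map $u\mapsto\lambda(u\Phi)$ sends the Haar measure of $\Gamma(\mathfrak a)$ to that of $\lambda(\Phi)+\mathfrak a$.
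\end{lem}
\begin{proof}
We may assume that $A$ is finite. Squaring is bijective on $1+\mathfrak a$. So the action of $1+\mathfrak a$ on $\Gamma(\mathfrak a)\Phi$ permutes the fibres of $\lambda$ over $\lambda(\Phi)+\mathfrak a$ transitively.
\end{proof}

Let $\q$ be a Steinberg prime, $q=N\q$, and $\sigma\in G_{K_\q}$ a Frobenius element. Let $\tau$ generate the $\ZZ_p$-quotient of tame inertia. A lift $\rho$ of $\rhob|_{G_{K_\q}}$ is given by $\Phi=\rho(\sigma)$ and $\rho(\tau)$, subject to $\Phi\rho(\tau)\Phi^{-1}=\rho(\tau)^q$. We call $\rho$ \emph{semistable} if $\rho(\tau)=1+wE(\Phi)$ for some $w\in\m_A$. The relation then reads
$$wF=0,\qquad\text{where } F=\lambda(\Phi)-q.$$
We call $\rho$ \emph{Steinberg} if moreover $F=0$. Multiplying $\Phi$ by a power of $1+wE$ changes neither $\lambda(\Phi)$ nor the line spanned by $E$. So these conditions do not depend on the choice of $\sigma$ and $\tau$.

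\begin{lem}[cf.\ \cite{Bo}, \cite{Ra}]\label{st}
The Steinberg lifting ring is a power series ring over $W$ in $n^2-1$ variables. If $\q$ is nice, then every lift is semistable.
\end{lem}
\begin{proof}
The action of $1+\m_A$ identifies the space of all $\Phi$ with the product of the locus $\lambda=q$ and the formal multiplicative group. So this locus is formally smooth of relative dimension $n^2-2$, and $w$ is one further free variable.

Suppose that $\q$ is nice. We have $M_n(A)=AE\oplus V$, where $V=\{Y:e_\alpha Ye_\beta=0\}$, and $\Ad\Phi-q$ is an automorphism of $V$. Write $\rho(\tau)=1+wE+Y$ with $Y\in V$, and let $J$ be the ideal generated by the entries of $Y$. Then $\rho(\tau)^q\equiv1+qwE+qY\pmod{\m_AJ}$. Hence $(\Ad\Phi-q)Y\equiv0\pmod{\m_AJ}$. So $J=\m_AJ$, and $J=0$.
\end{proof}

\subsection{The image of the universal deformation}
From here until the end of \S\ref{mainsec}, we assume (H). Let $R$ be a non-zero quotient of $R_S$, with maximal ideal $\m$ and universal representation $\rho$. Put $\g=\mathfrak{sl}_n(R)$, with the adjoint action of $G$. For an $R$-module $M$ of finite cardinality, put
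$$\g_M=\g\otimes_RM,\qquad \g_M^*=\Hom(\g_M,\mu_{p^\infty}).$$
Let $G'$ be the closed commutator subgroup of $G$, and let $H=\ker\rho\cap\ker\epsilon$. Part (2) of the next lemma is a variant of results in \cite{Bos2} and \cite{Man}.

\begin{lem}\label{image}
\begin{enumerate}
\item For $A\in\calC$, the additive span of $\Ad(\SL_n(A))$ is $\End_A(\mathfrak{sl}_n(A))$.
\item $\rho(G')=\SL_n(R)$.
\item $H^i(G/H,\g_M^*)=0$ for all $i$. A class in $H^1(K,\g_M^*)$ which is trivial at every place is zero.
\end{enumerate}
\end{lem}
\begin{proof}
(1) The span $\mathcal A$ is a ring. As $\mathfrak{sl}_n(\FF)$ is absolutely irreducible, $\mathcal A$ generates the endomorphism ring as an $A$-module. Let $b(Y)=E_{12}YE_{12}$, where $E_{12}$ is the elementary matrix. For $a\in A$, we have
$$(\Ad(1+aE_{12})-1)(\Ad(1+E_{12})-1)=-2ab.$$
So $\mathcal A$ contains $Ab$, and hence the two-sided ideal of the endomorphism ring generated by $b$. This is the unit ideal, because $b\not\equiv0\pmod{\m_A}$.

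(2) We have $\rhob(G')=\SL_n(\FF)$, as this group is perfect. By (1) for $\FF$, the image of $\rho(G')\cap\Gamma(\m^k)$ in $\mathfrak{sl}_n(\FF)\otimes\m^k/\m^{k+1}$ is $\mathfrak{sl}_n(\FF)\otimes U_k$ for a subspace $U_k$. Commutators give $U_{k+1}\supset U_1U_k$. So it suffices to prove that $U_1=\m/\m^2$.

If not, then $R$ has a quotient $A$ of length $2$ such that $G'\to\SL_n(A)$ factors through $\SL_n(\FF)$. We cannot have $A=W/p^2$. Indeed, for $p\ge5$, every lift of $1+E_{12}$ to this ring has $p$-th power $1+pE_{12}\neq1$. So $A$ is the ring of dual numbers, and it defines a non-zero class in $H^1(G,\g_\FF)$. The restriction of this class to $G'$ is non-zero, because $\g_\FF^{G'}=0$. But it is inflated from $H^1(\SL_n(\FF),\g_\FF)$, which vanishes by \cite[Table 4.5]{CPS} (see \cite[Theorem 3.2]{Man}).

(3) Choose $\gamma\in G$ with $\rhob(\gamma)$ scalar and $\omega(\gamma)\ne1$, and replace it by its prime-to-$p$ part. Then $\rho(\gamma)$ is scalar, so $\gamma$ is central in $G/H$. It acts on $\g_M^*$ by $\epsilon(\gamma)$. Hence the unit $\epsilon(\gamma)-1$ kills $H^i(G/H,\g_M^*)$. An everywhere trivial class lies in $H^1(G,\g_M^*)$ and vanishes on $H$ by Chebotarev's theorem. So it is zero.
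\end{proof}

\begin{rem}\label{exist}
By {\rm(H)}, we can choose $\gamma$ above with $a=\omega(\gamma)\ne\pm1$. Take $\delta\in G'$ with $\rhob(\delta)=\diag(a,a^{-1},1,\dots,1)$. Primes with a Frobenius element close to $\delta\gamma^2$ are Steinberg primes, so these have positive density. They are nice if $a$ has order at least $5$, or if $n=2$ and $a$ has order $3$. For $K=\QQ$ and $n=2$, one of these can always be arranged.
\end{rem}

We will use Chebotarev's theorem in the following form.

\begin{lem}\label{cheb}
Let $C$ be a coset of an open normal subgroup of $G$, and let $U\subset C$ be open of full measure. Then almost all primes which have a Frobenius element in $C$ have one in $U$.
\end{lem}
\begin{proof}
The elements whose conjugacy class meets $C$ but not $U$ form a closed, conjugation-stable set. It is covered by finitely many conjugates of $C\setminus U$, so it has measure $0$. It is therefore contained in open and closed conjugation-stable sets of arbitrarily small measure. We apply Chebotarev's theorem to these sets.
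\end{proof}

\section{Bertini theorems}\label{bertini}

\subsection{Generic power series and their derivatives}
Let $P=W[[t_1,\dots,t_s]]$ and $\partial_j=\partial/\partial t_j$. Let $P[y]$ be the polynomial ring in variables $y_{ij}$, where $i$ runs over a finite set $I$ and $0\le j\le s$. An element $b\in P^I$ defines a map $P[y]\to P$ by
$$y_{i0}\mapsto b_i,\qquad y_{ij}\mapsto\partial_jb_i\quad(j\ge1).$$
For a closed set $Z\subset\Spec P[y]$, let $Z(b)$ be its inverse image in $\Spec P$.

\begin{lem}\label{jets}
Let $k\ge0$, and suppose that every point of $Z$ has height at least $s+1-k$. Then the set of $b$ with $\dim Z(b)\le k$ is open and has full measure.
\end{lem}
\begin{proof}
The set $Z(b)$ is cut out by finitely many elements which depend continuously on $b$. It has dimension at most $k$ if and only if these elements, together with some $k$ elements of $\m_P$, generate an ideal containing a power $\m_P^c$. By Nakayama's lemma, this persists when the generators are changed modulo $\m_P^{c+1}$. So our set $U$ is open. So is the set $U_p$ of those $b$ with $\dim(Z(b)\cap V(p))\le k$.

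We will substitute for the variables one at a time, using the following remark. Suppose that all points of a closed set have height at least $c$, and that $y_{ij}-a$, with $a\in P$, vanishes at none of its generic points. Then the points of its intersection with the hyperplane $y_{ij}=a$ have height at least $c+1$. So they have height at least $c$ inside this hyperplane.

We first work over $\Spec(P/p)\setminus\{\m_P\}$. There the points of $Z$ have height at least $s-k$. Fix $b$, and put
$$b_i'=b_i+a_{i0}^p+\sum_{j\ge1}t_ja_{ij}^p,$$
with independent Haar random $a_{ij}\in P$. Modulo $p$, we have $\partial_jb_i'=\partial_jb_i+a_{ij}^p$. We substitute first for the $y_{ij}$ with $j\ge1$, and then for the $y_{i0}$. Each step replaces $y_{ij}$ by $a+a_{ij}^p$, where $a$ is already determined.

Consider a generic point of the current closed set, lying over a prime $\p\ne\m_P$. The $a_{ij}$ for which $y_{ij}-a-a_{ij}^p$ vanishes there lie in a single coset of $\p$. This coset has measure $0$, because $P/\p$ is infinite. By the remark, $b'\in U_p$ with probability $1$. If $b$ is itself Haar random, then so is $b'$. Hence $U_p$ has full measure.

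Now fix $b\in U_p$, and put $b_i'=b_i+pa_{i0}+p\sum_{j\ge1}t_ja_{ij}$, with independent Haar random $a_{ij}\in W$. Then $b'\in U_p$. We repeat the argument over $\Spec P[1/p]$, where each generic point excludes at most one value of $a_{ij}$. With probability $1$, all points of $Z(b')\setminus V(p)$ have height at least $s+1-k$, so that $b'\in U$. Hence $U$ has full measure.
\end{proof}

\begin{lem}\label{section}
Let $A\in\calC$ and $e\in\ZZ$. For generic $b\in\m_A$,
$$\dim\Sing_{e-1}(A/(b))\le\max(0,\ \dim\Sing_e(A)-1).$$
\end{lem}
\begin{proof}
Write $A$ as a quotient of $P$, and put $\delta=\dim\Sing_e(A)$. Let $Z\subset\Spec A[y_0,\dots,y_s]$ be the closed set where $y_0=0$ and the quotient of the fibre of $\Omega_A$ by $\sum_{j\ge1} y_jdt_j$ has dimension at least $e-1$. Then $Z(b)=\Sing_{e-1}(A/(b))$.

Consider a point of $Z$ over $\p\in\Spec A$. Its height in $P[y]$ is the height of $\p$ in $P$ plus its height in the fibre. If $\p\in\Sing_e(A)$, this is at least $(s+1-\delta)+1$. Otherwise $r=r_A(\p)\le e-1$, so the vector $\sum y_jdt_j$ must vanish. The height is then at least $(s-r)+(r+1)$, by Lemma~\ref{jac}(1). We conclude by Lemma~\ref{jets}.
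\end{proof}

\subsection{Equations with generic constant terms}
The point of the next result is that it holds for every choice of the higher order terms in $w$.

\begin{prop}\label{key}
Let $A\in\calC$, $f_1,\dots,f_h\in\m_A$ and $e\in\ZZ$. For generic $(b,g)\in\m_A\times A^h$, the following holds. Let $F,\tilde g_1,\dots,\tilde g_h\in A[[w]]$ be any series with constant terms $b,g_1,\dots,g_h$, and put
$$B=A[[w]]/(F,\ f_1-w\tilde g_1,\ \dots,\ f_h-w\tilde g_h).$$
Then the closure of $\Sing_{e-h}(B)\setminus V(w)$ has dimension at most $\max(1,\ \dim\Sing_e(A)-h)$.
\end{prop}
\begin{proof}
Write $A$ as a quotient of $P$, and lift the $f_i$ to $P$. Put $\delta=\dim\Sing_e(A)$ and $k=\max(0,\delta-h-1)$. Take $I=\{0,\dots,h\}$, and put
$$v_0=\sum_{j\ge1}y_{0j}dt_j,\qquad v_i=df_i-w\sum_{j\ge1}y_{ij}dt_j\quad(1\le i\le h).$$
Let $Z^\circ\subset\Spec P[w,w^{-1},y]$ be the closed set of points lying over $\Spec A$ at which
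\begin{enumerate}
\item[(a)] $y_{00}=0$, and $f_i=wy_{i0}$ for $1\le i\le h$;
\item[(b)] the quotient of the fibre of $\Omega_A$ by $v_0,\dots,v_h$ has dimension at least $e-h-1$.
\end{enumerate}

We claim that every point of $Z^\circ$ has height at least $s+1-k$. Let $\p\in\Spec A$ be its image, and consider the fibre over $\Spec P[w,w^{-1}]$ which contains it. As $w$ is invertible, (a) has codimension $h+1$ in this fibre. If $\p\in\Sing_e(A)$, the height is therefore at least $(s+1-\delta)+(h+1)$.

Otherwise $r=r_A(\p)\le e-1$, and (b) forces $v_0,\dots,v_h$ to be linearly dependent. The map $(y_{ij})_{j\ge1}\mapsto(v_0,\dots,v_h)$ is affine linear and surjects onto the $(h+1)$-tuples in a space of dimension $r$. The dependent tuples have codimension $\max(0,r-h)$. So the height is at least
$$(s-r)+(h+1)+\max(0,r-h)\ge s+1.$$
This proves the claim.

Let $Z$ be the closure of $Z^\circ$ in $\Spec P[w,y]$, and let $Z_0=Z\cap V(w)\subset\Spec P[y]$. No component of $Z$ lies in $V(w)$. So every point of $Z_0$ has height at least $s+1-k$ in $P[y]$. By Lemma~\ref{jets}, we have $\dim Z_0(b,g)\le k$ for generic $(b,g)\in\m_P\times P^h$. We show that the image in $\m_A\times A^h$ of any such $(b,g)$ has the required property.

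Lift $F,\tilde g_i$ to elements of $P[[w]]$ with constant terms $b,g_i$. These series and their derivatives $\partial_j$ define a map $\Spec P[[w]]\to\Spec P[w,y]$. At a point of $\Spec B$, the quotient in (b) is the fibre of $\Omega_B$ modulo $dw$. So the map sends $\Sing_{e-h}(B)\setminus V(w)$ into $Z^\circ$, and it sends the closure $Y$ of this set into $Z$. On $V(w)$, it is the map defined by $(b,g)$. Hence $Y\cap V(w)\subset Z_0(b,g)$. Since $w$ lies in the maximal ideal of $P[[w]]$, we get $\dim Y\le k+1$.
\end{proof}

\section{Increasing the ramification}\label{ram}

We fix a local condition $\Lambda$, and write $R=R_\Lambda$ and $R^\q=R^\q_\Lambda$.

\subsection{The obstruction module}
Let $R^\square$ classify deformations $\rho_A$ of type $\Lambda$ together with matrices $a_v\in\Gamma(\m_A)$ for $v\in S$, up to simultaneous change of basis. Then $R^\square=R[[z_1,\dots,z_\nu]]$. The lifts $a_v^{-1}\rho_A|_{G_{K_v}}a_v$ make it a $\Lambda$-algebra. We need Kisin's presentation of $R^\square$ over $\Lambda$ \cite{Ki}, in a form which keeps track of the relations.

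For an $R$-module $M$ of finite cardinality, let $T(M)$ be the Pontryagin dual of $H^1(G,\g_M^*)$. By Lemma~\ref{image}(3), $H^0(G,\g_M^*)=0$ for all $M$. So the functor $T$ is right exact. Hence $T(M)=T\otimes_RM$, where $T=\varprojlim_k T(R/\m^k)$ is a finitely generated $R$-module. Let $o_1,\dots,o_h$ be a minimal set of generators of $T$.

Let $B\to B/M$ be a surjection of $\Lambda$-algebras in $\calC$ with $M^2=0$, and let $\pi:R^\square\to B/M$ be a map of $\Lambda$-algebras. We define a class $\ob\in T\otimes_RM$. Suppose first that $B$ is finite.

For $v\in S$, the map $\Lambda\to B$ gives a local lift over $B$. Conjugating it by a lift of $\pi(a_v)$ gives a lift $\rho_v$ of $\pi\circ\rho|_{G_{K_v}}$. For $v\notin S$, let $\rho_v$ be any unramified lift. The obstruction in $H^2(K,\g_M)$ to lifting $\pi\circ\rho$ is thus trivial at every place. It vanishes by Lemma~\ref{image}(3) and Poitou--Tate duality \cite[8.6.7]{NSW}. So we can choose a lift $\rho_B:G_K\to\GL_n(B)$. Let $c_v\in H^1(K_v,\g_M)$ be the class defined by $\rho_B|_{G_{K_v}}=(1+c_v)\rho_v$, and put
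\begin{equation}\label{obdef}
\ob(\varphi)=\sum_v\inv_v(c_v\cup\varphi)\qquad\text{for }\varphi\in H^1(G,\g_M^*).
\end{equation}
Unramified classes are orthogonal at $v\notin S$. This and the reciprocity law show that the sum is finite and independent of the choices. It is functorial in the extension.

By the Poitou--Tate sequence \cite[8.6.10]{NSW}, $\ob=0$ if and only if there is a global class which equals $c_v$ for $v\in S$, and equals $c_v$ up to an unramified class for $v\notin S$. This holds if and only if $\pi$ lifts to a map of $\Lambda$-algebras $R^\square\to B$. For general $B$, we pass to the limit over the finite quotients $B/\m_B^k$. The criterion remains true by compactness.

\begin{lem}\label{pres}
There is a presentation $R^\square=\Lambda[[x_1,\dots,x_h]]/(f_1,\dots,f_h)$ with the following properties.
\begin{enumerate}
\item For $B,M,\pi$ as above and any lifts $\tilde x_j\in B$ of the $\pi(x_j)$, we have $\ob=\sum_io_i\otimes f_i(\tilde x)$.
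\item Let $J=(\partial f_i/\partial x_j)$. For every finitely generated $R^\square$-module $M$, the sequence
$$M^h\xrightarrow{\ J\ }M^h\xrightarrow{\ (o_i)\ }T\otimes_RM\longrightarrow0$$
is exact.
\end{enumerate}
\end{lem}
\begin{proof}
Let $M$ be an $R^\square$-module of finite cardinality. A $\Lambda$-derivation $R^\square\to M$ is a cocycle of $G$ in $\g_M$ with a trivialization at each $v\in S$, up to global coboundaries. Hence
\begin{equation}\label{count}
|\mathrm{Der}_\Lambda(R^\square,M)|=\Big|\ker\Big(H^1(G,\g_M)\to\prod_{v\in S}H^1(K_v,\g_M)\Big)\Big|\cdot\prod_{v\in S}|H^0(K_v,\g_M)|=|T(M)|.
\end{equation}
The second equality is the Greenberg--Wiles formula \cite[8.7.9]{NSW}. Taking $M=\FF$, we get a surjection $\Lambda[[x_1,\dots,x_h]]\to R^\square$ which is bijective on cotangent spaces relative to $\Lambda$. Let $I$ be its kernel. Write the obstruction for $\Lambda[[x]]/I^2\to R^\square$ as $\sum o_i\otimes f_i$ with $f_i\in I$. Then (1) follows by functoriality.

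The obstruction for $Q=\Lambda[[x]]/(I^2+(f))\to R^\square$ vanishes, so this map has a section. The composite $Q\to R^\square\to Q$ is surjective on relative cotangent spaces, hence surjective. As $Q$ is Noetherian, it is injective. So $I=I^2+(f)$, and $I=(f)$.

For (2), we may assume that $M$ is finite. Applying (1) to the split extension $R^\square\oplus M$ shows that the sequence is a complex. We have $|\mathrm{coker}\,J|=|\ker J|=|\mathrm{Der}_\Lambda(R^\square,M)|$. So \eqref{count} gives exactness.
\end{proof}

\begin{cor}\label{lower}
If $\Lambda$ is equidimensional, then every component of $\Spec R_\Lambda$ has dimension at least $d(\Lambda)$. If $\dim R_\Lambda=d(\Lambda)$ and $\Lambda$ is Cohen--Macaulay (resp.\ a complete intersection), then so is $R_\Lambda$. The same statements hold for $R^\q_\Lambda$.
\end{cor}
\begin{proof}
The statements for $R_\Lambda$ follow from the presentation. The ring $R^\q_\Lambda$ is attached to a local condition for $S\cup\{\q\}$. By Lemma~\ref{st}, this condition is a power series ring over $\Lambda$ with the same value of $d$.
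\end{proof}

\subsection{Equidistribution of Frobenius elements}
Let $C$ be a coset of $\ker\rhob\cap\ker\omega$, given with distinct simple eigenvalues $\alpha,\beta\in\FF$ of $\rhob(C)$ such that $\alpha=\omega(C)\beta$. There are finitely many such triples, so we may treat one at a time. For $\sigma\in C$, put
$$F_\sigma=\lambda(\rho(\sigma))-\epsilon(\sigma)\in\m,\qquad E_\sigma=E(\rho(\sigma))\in\g.$$
Let $M$ be a finite $R$-module killed by $F_\sigma$, and let $m\in M$. Then $\sigma$ acts on $E_\sigma\otimes m$ by $\epsilon(\sigma)$. So for a cocycle $\varphi$ with values in $\g_M^*$, the value $\varphi(\sigma)(E_\sigma\otimes m)$ depends only on the class of $\varphi$. Taking $M=R/(F_\sigma,\m^k)$ and $m=1$ for all $k$, we get an element $g_\sigma\in T/F_\sigma T$. For all $M$ and $m$ as above, it satisfies
\begin{equation}\label{gdef}
(g_\sigma\otimes m)(\varphi)=\varphi(\sigma)(E_\sigma\otimes m).
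\end{equation}

\begin{prop}\label{equi}
Let $\mathcal U\subset\m\times T$ be open of full measure. For generic $\sigma\in C$, there is a lift $g\in T$ of $g_\sigma$ such that $(F_\sigma,g)\in\mathcal U$.
\end{prop}
\begin{proof}
The condition is open, because $F_\sigma$ and $g_\sigma$ are locally constant modulo each power of $\m$.

Define a continuous homomorphism $\theta:H\to\Hom_R(\g,T)$ by $\theta(\gamma)(Y)(\varphi)=\varphi(\gamma)(Y)$. We claim that it is surjective. For $\delta\in G'$, we have $\theta(\delta\gamma\delta^{-1})=\theta(\gamma)\circ\Ad\rho(\delta)^{-1}$. By parts (1) and (2) of Lemma~\ref{image}, $\theta(H)$ is therefore stable under $\End_R(\g)$. So it equals $\Hom_R(\g,T')$ for a submodule $T'$ of $T$. If $T'\ne T$, then some non-zero $\varphi\in H^1(G,\g_\FF^*)$ is orthogonal to the image of $T'$ in $T/\m T$. This $\varphi$ vanishes on $H$, contradicting Lemma~\ref{image}(3). The claim follows.

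The group $G'\cap\ker\rhob$ lies in $\ker\epsilon$ and surjects onto $\Gamma(\m)$. By Lemma~\ref{haar}, $F_\sigma$ is Haar distributed in $\m$. So for almost every $\sigma$, the fibre of $\mathcal U$ over $F_\sigma$ has full measure in $T$. Fix such a $\sigma$. For $\gamma\in H$, we have
$$F_{\gamma\sigma}=F_\sigma,\qquad g_{\gamma\sigma}=g_\sigma+\theta(\gamma)(E_\sigma).$$
Since $E_\sigma$ is part of a basis of $\g$, the element $\theta(\gamma)(E_\sigma)$ is Haar distributed in $T$. So $\gamma\sigma$ satisfies the condition for almost every $\gamma\in H$. We conclude by Fubini's theorem.
\end{proof}

\subsection{Equations for the Steinberg ring}
We first remove the framing variables. Choose $z_1',\dots,z_\nu'\in\Lambda[[x]]$ whose images in $R^\square$ are congruent to $z_1,\dots,z_\nu$ modulo the square of the maximal ideal. Then $R^\square=R\oplus(z')$. Put $A=\Lambda[[x]]/(z')$. We get a surjection $\pi_A:A\to R$ with kernel $(f_1,\dots,f_h)$.

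\begin{prop}\label{equations}
Let $\q$ be a Steinberg prime with Frobenius element $\sigma\in C$. Let $(b,g)\in\m_A\times A^h$ satisfy
$$\pi_A(b)=F_\sigma,\qquad \sum_i\pi_A(g_i)o_i\equiv g_\sigma\pmod{F_\sigma T}.$$
Then there are $F,\tilde g_i\in A[[w]]$ with constant terms $b,g_i$, and a surjection
$$A[[w]]/(F,\ f_1-w\tilde g_1,\ \dots,\ f_h-w\tilde g_h)\longrightarrow R^\q$$
sending $w$ to the element $w$ of \S\ref{stsec}, for a suitable choice of $\tau$. Moreover, $R^\q/(w)=R/(F_\sigma)$.
\end{prop}
\begin{proof}
For an unramified module and an unramified class $\varphi$, the local Tate pairing is given by
$$\inv_\q(c\cup\varphi)=\varphi(\sigma)(c(\tau)),$$
once $\tau$ is normalized, including its sign, by our identification of $\mu_{p^\infty}$ with $\QQ_p/\ZZ_p$. We use this $\tau$.

Let $R^{\rm ss}$ classify the deformations of type $\Lambda$ which are unramified outside $S\cup\{\q\}$ and semistable at $\q$. Then $R^{\rm ss}/(w)=R$, and we choose the universal representation over $R^{\rm ss}$ so that it lifts $\rho$. The ring $R^\q$ is the quotient of $R^{\rm ss}$ by $\lambda(\Phi)-N\q$. This element lifts $F_\sigma$ and kills $w$. The last assertion follows.

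Let $B=R^{\rm ss}[[z]]/(w^2)$ and $M=wB$. Then $B\to R^\square$ is a square-zero extension of $\Lambda$-algebras, and $F_\sigma M=0$. We compute its obstruction, taking for $\rho_B$ the universal representation. We can take $c_v=0$ for all $v\ne\q$, while $c_\q(\tau)=E_\sigma\otimes w$. So \eqref{obdef} and \eqref{gdef} give
$$\ob=g_\sigma\otimes w.$$

Since $R^\square=R\oplus(z')$, we can lift $b,g_i$ to elements $b',g_i'\in\Lambda[[x]]$ whose images in $R^\square$ are $\pi_A(b),\pi_A(g_i)\in R$. Choose lifts $\tilde x_j\in B$ of the $x_j$. Lemma~\ref{pres}(1) gives
$$\sum_io_i\otimes\big(f_i(\tilde x)-wg_i'(\tilde x)\big)=0\quad\text{in }T\otimes_RM.$$
By Lemma~\ref{pres}(2), we can change $\tilde x$ by an element of $M^h$ so that $f_i(\tilde x)=wg_i'(\tilde x)$ for all $i$.

Lifting $\tilde x$ to $R^{\rm ss}[[z]]$ gives a surjection $\Lambda[[x,w]]\to R^{\rm ss}[[z]]$ which sends each $f_i-wg_i'$ into $(w^2)$. So its kernel contains elements $f_i-w\tilde g_i$ with $\tilde g_i\equiv g_i'\pmod w$. Likewise, $\lambda(\Phi)-N\q$ has a preimage $F\equiv b'\pmod w$. We obtain a surjection
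$$\Lambda[[x,w]]/(F,\ f_1-w\tilde g_1,\ \dots,\ f_h-w\tilde g_h)\longrightarrow R^\q[[z]].$$
The images of $z_1',\dots,z_\nu'$ are coordinates of $R^\q[[z]]$ over $R^\q$, because they are coordinates modulo the maximal ideal of $R^\q$. Dividing by them proves the proposition.
\end{proof}

\subsection{The singular locus after increasing the ramification}\label{mainsec}

\begin{thm}\label{main}
Assume {\rm(H)}. Let $\Lambda$ be any local condition and let $d$ be any integer. For almost all Steinberg primes $\q$:
\begin{enumerate}
\item the closure of $\Sing_d(R^\q_\Lambda)\setminus V(w)$ has dimension at most $\max(1,\ \dim\Sing_{d+\nu}(\Lambda)-\nu)$;
\item $\dim\Sing_{d-1}(R^\q_\Lambda/(w))\le\max(0,\ \dim\Sing_d(R_\Lambda)-1)$.
\end{enumerate}
\end{thm}
\begin{proof}
Put $\delta=\dim\Sing_{d+\nu}(\Lambda)$. Then $\Sing_{d+\nu+h}(\Lambda[[x]])$ has dimension $\delta+h$. The condition imposed on each $z_i'$ is open and non-empty. So, by Lemma~\ref{section}, we can choose these elements successively so that
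$$\dim\Sing_{d+h}(A)\le\max(0,\ \delta+h-\nu).$$
This choice does not involve $\q$.

For generic $(b,g)\in\m_A\times A^h$, the conclusion of Proposition~\ref{key} holds with $e=d+h$, and $\pi_A(b)$ satisfies the conclusion of Lemma~\ref{section} for $R$ with $e=d$. Take an open set of full measure of such pairs. Let $\mathcal U\subset\m\times T$ be its image under the surjective homomorphism
$$(b,g)\longmapsto\Big(\pi_A(b),\ \sum_i\pi_A(g_i)o_i\Big).$$
By Proposition~\ref{equi} and Lemma~\ref{cheb}, almost every Steinberg prime satisfies the hypothesis of Proposition~\ref{equations} with such a pair $(b,g)$. Part (1) now follows from Proposition~\ref{key} and \eqref{easy}. Part (2) follows from $R^\q/(w)=R/(F_\sigma)$.
\end{proof}

\begin{cor}\label{finite}
For almost all Steinberg primes $\q$, the closure of $\Spec R^\q_\Lambda\setminus V(w)$ has dimension at most $\max(1,d(\Lambda))$. If $d(\Lambda)\le1$, then $R^\q_\Lambda$ has only finitely many $\overline\QQ_p$-points which are ramified at $\q$.
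\end{cor}
\begin{proof}
Take $d=-\nu$ in Theorem~\ref{main}(1). For the second statement, note that a ring in $\calC$ of dimension at most $1$ has finitely many $\overline\QQ_p$-points.
\end{proof}

For example, the second statement applies to even $2$-dimensional representations over $\QQ$, with $\Lambda=\Lambda^{\rm univ}$.

\begin{proof}[Proof of Theorem~\ref{A}]
Take $\Lambda=\Lambda^{\rm univ}$, and note that $d_0\ge1$. By Lemma~\ref{st} and the relation $wF=0$, the schemes $\Spec R_{S\cup\{\q\}}$ and $\Spec R^\q_\Lambda$ agree outside $V(w)=\Spec R_S$. So Corollaries~\ref{lower} and \ref{finite} give the first statement.

The ring $\Lambda$ is generically smooth, since each $R_v$ is reduced and $W$-flat. So Theorem~\ref{main}(1) bounds the dimension of the closure of $\Sing_{d_0}(R^\q_\Lambda)\setminus V(w)$ by $\max(1,d_0-1)$. This gives the second statement.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{B}]
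As $\Lambda$ is good and $d\ge3$, the bound in Theorem~\ref{main}(1) is at most $d-2$. Combining both parts of that theorem with \eqref{easy}, we get for almost all $\q$
\begin{equation}\label{drop}
\dim\Sing_d(R^\q_\Lambda)\le\max(d-2,\ \dim\Sing_d(R_\Lambda)-1).
\end{equation}

In case (1), we have $\dim\Sing_d(R_\Lambda)\le d-1$, so the right side is $d-2$. By Corollary~\ref{lower}, every component of $\Spec R^\q_\Lambda$ has dimension at least $d$. It therefore has a point outside $\Sing_d$, and it has dimension $d$ by Lemma~\ref{jac}(1). Corollary~\ref{lower} shows that $R^\q_\Lambda$ is Cohen--Macaulay, and that it is a complete intersection if $\Lambda$ is. So it is good.

If $w$ were zero in $R^\q_\Lambda$, then $\Sing_{d-1}(R^\q_\Lambda/(w))$ would have dimension $d$, by Lemma~\ref{jac}(1). This contradicts Theorem~\ref{main}(2). So the universal deformation is ramified at $\q$.

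For (2), adding a Steinberg condition preserves (H), the goodness of the local condition, and $d$. So we can apply \eqref{drop} $r$ times. The last ring has $\dim\Sing_d\le\max(d-2,\dim R_\Lambda-r)=d-2$, and we conclude as before.
\end{proof}

\subsection{Unobstructed pseudo-representations}
We now drop (H) and use the notation of Theorem~\ref{Dthm}. Put $G=G_{\QQ,Np}$. By symmetry, it suffices to treat the primes $\ell$ with $p\nmid\ell^2-1$ and $\chi^{-1}|_{G_{\QQ_\ell}}=\omega$, and we may assume that one exists. The statement is preserved by twisting and by enlarging $\FF$. So we assume that $\chi_2=1$ and that $\FF$ is generated by the values of $\chi$. A hat denotes the Teichm\"uller lift.

Let $\rhob=\left(\begin{smallmatrix}\chi&*\\0&1\end{smallmatrix}\right)$ be the non-split extension for $G$. Let $R$ and $R^\ell$ be its deformation rings with determinant $\hat\chi$, for $G$ and for $G_{\QQ,N\ell p}$. The maximal abelian pro-$p$ quotient of each group is $\ZZ_p$, through the map $\kappa$ defined by $\epsilon=\hat\omega(1+p)^\kappa$. So the deformation rings with free determinant are $R[[t]]$ and $R^\ell[[t]]$. We use three results of Deo.
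\begin{enumerate}
\item[(i)] $R[[t]]$ is a power series ring over $W$ in three variables \cite[Lemma 4.3]{D}.
\item[(ii)] $H^1(G_{\QQ,N\ell p},\ad\rhob)$ has dimension $4$, and $H^2(G_{\QQ,N\ell p},\ad\rhob)$ has dimension $1$ \cite[proof of Proposition 4.8]{D}.
\item[(iii)] If $p$ is not a zero-divisor in $R^\ell[[t]]$, then $\mathcal R^{{\rm pd},\ell}_{\rhob_0}\simeq R^\ell[[t]]$ \cite[Proposition 3.14]{D}.
\end{enumerate}

Choose $\gamma_0\in G$ of pro-order prime to $p$ such that $\chi(\gamma_0)$ generates $\chi(G)$. Choose a basis in which the universal deformation satisfies $\rho(\gamma_0)=\diag(\hat\chi(\gamma_0),1)$. Let $\mathfrak c\subset\m_R$ be the ideal generated by the lower left entries of $\rho$.

A non-zero linear form on $\mathfrak c/\m_R\mathfrak c$ turns these entries into a non-zero cocycle for $\chi^{-1}$. This cocycle vanishes at $\gamma_0$, so it is not a coboundary. As $H^1(G,\chi^{-1})$ has dimension $1$, we get $\mathfrak c=(Y)$ for some $Y$. Modulo $Y$, the diagonal entries of $\rho$ are $\hat\chi(1+X)^\kappa$ and $(1+X)^{-\kappa}$ for some $X\in\m_R$. A deformation to the dual numbers which kills $X$ and $Y$ is trivial, since $H^1(G,\chi)$ has dimension $1$. So (i) gives $R=W[[X,Y]]$.

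\begin{lem}\label{redimage}
The group $\rho(\ker\chi\cap\ker\epsilon)$ contains $\Gamma(YR)$.
\end{lem}
\begin{proof}
Let $\Delta$ be the pro-$p$ group of all $\left(\begin{smallmatrix}a&b\\Yc&d\end{smallmatrix}\right)\in\SL_2(R)$ such that $a\equiv(1+X)^k\pmod Y$ for some $k\in\ZZ_p$. Reducing $(k,b,c)$ defines a homomorphism $\Delta\to\FF_p\times\FF\times\FF$. We claim that every continuous homomorphism $\mu:\Delta\to\FF_p$ factors through it.

Write $u^+$ and $u^-$ for the upper and lower unipotent matrices, and $D(a)=\diag(a,a^{-1})$. Conjugation by $D(1+X)$ and $D(1+Y)$ shows that $\mu$ kills $u^+(\m_R)$ and $u^-(Y\m_R)$. For $y\in YR$, the identity
$$u^+(1)\,u^-(y)=u^-\big(y/(1+y)\big)\,D(1+y)\,u^+\big(1/(1+y)\big)$$
then shows that $\mu$ kills $D(1+y)$. Every element of $\Delta$ is a product $u^-Du^+$ of elements of $\Delta$, so the claim follows.

We have $\rho(\ker\chi)\subset\Delta$. Its image in $\FF_p\times\FF\times\FF$ projects non-trivially to each factor, because $\kappa\ne0$, $\rhob$ is non-split, and $Y$ generates $\mathfrak c$. This image is stable under $\gamma_0$, which acts on the factors through $1,\chi,\chi^{-1}$. These are simple $\FF_p[\gamma_0]$-modules. They are pairwise non-isomorphic, because $\chi$ takes the value $\ell^{-1}\in\FF_p\setminus\{\pm1\}$. So the image is everything, and $\rho(\ker\chi)=\Delta$ by the Frattini argument.

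The subgroup $\ker\chi\cap\ker\omega$ has index prime to $p$ in $\ker\chi$, so it also surjects onto $\Delta$. Its elements mapping into $\Gamma(YR)$ have $\kappa=0$, so they lie in $\ker\epsilon$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Dthm}]
Let $C$ be a coset of $\ker\chi\cap\ker\omega$ on which $\chi^{-1}=\omega\ne\pm1$. For $\sigma\in C$, put $F_\sigma=\lambda(\rho(\sigma))-\epsilon(\sigma)$, with $\alpha=1$ and $\beta=\chi(\sigma)$. We claim that for generic $\sigma\in C$,
\begin{equation}\label{isol}
V(F_\sigma,\ \partial_XF_\sigma,\ \partial_YF_\sigma)\subset\{\m_R\}.
\end{equation}
This condition is open, and we may assume that $k=\kappa(\sigma)\ne0$. We have
$$F_\sigma\equiv\hat\omega(\sigma)\big((1+X)^{-2k}-(1+p)^k\big)\pmod Y.$$
The right side is non-zero modulo $p$, and its derivative is $k$ times a unit. So the set in \eqref{isol} meets $V(Y)$ at most in $\m_R$.

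Now multiply $\sigma$ by a random element of $\ker\chi\cap\ker\epsilon\cap\rho^{-1}(\Gamma(YR))$. By Lemmas~\ref{redimage} and \ref{haar}, this replaces $F_\sigma$ by $F_\sigma+Yb$, with $b$ Haar random in $R$. Where $Y\ne0$, the vanishing of $F_\sigma+Yb$ and of its two derivatives is a condition of codimension $3$ on $(b,\partial_Xb,\partial_Yb)$. We apply Lemma~\ref{jets} to the closure of this condition, with dimension bound $0$. This proves the claim.

By Lemma~\ref{cheb}, almost every $\ell$ under consideration has a Frobenius element satisfying \eqref{isol}. By Lemma~\ref{st}, there is a surjection $W[[X,Y,w]]\to R^\ell$ whose kernel $\mathfrak k$ satisfies
$$(wF)\subset\mathfrak k\subset(w)$$
for some $F\equiv F_\sigma\pmod w$. Put $B=W[[X,Y,w]]/(F)$, which is a hypersurface of dimension $3$. By \eqref{isol}, $\Sing_3(B)$ meets $V(w)$ at most in the closed point. So $\dim\Sing_3(B)\le1$, and $B$ is good. In particular, $F$ is a prime element which is not divisible by $p$. It is not divisible by $w$, since $F_\sigma\ne0$.

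By (ii), the ideal $\mathfrak k$ is principal and different from $(w)$. So $\mathfrak k=(wF)$, and $p$ is not a zero-divisor in $R^\ell$. Now (iii) gives $\mathcal R^{{\rm pd},\ell}_{\rhob_0}\simeq W[[X,Y,t,w]]/(wF)$, and the ring $B[[t]]$ is good.
\end{proof}

\section{Applications to Hecke algebras}\label{heckesec}

In this section we assume the hypotheses of Theorem~\ref{C}. We use the following result of Allen \cite[\S6]{Al}, which extends work of Gouv\^ea--Mazur \cite{GM} and B\"ockle \cite{Bo4}. It needs only the modularity of $\rhob$, its big image and the hypothesis above $p$.
\begin{quote}
For every finite $\Sigma\supset S$, the ring $R_\Sigma$ is reduced and $W$-flat of dimension $1+2[K:\QQ]$. If $K=\QQ$, then modular points are Zariski dense in the deformation space with free determinant.
\end{quote}
Since $p$ is odd, twisting shows that $R_\Sigma$ does not depend on the choice of $\psi$.

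\begin{lem}\label{localcomp}
Let $k$ be the number of finite $v\in S$ with $v\nmid p$ at which $\rhob$ is a twist of $1\oplus\omega$. Then $\Lambda^{\rm univ}$ has $2^k$ irreducible components, and each is a formally smooth local condition.
\end{lem}
\begin{proof}
The ring $R_v$ is formally smooth unless $v$ is finite and there is a non-zero map $\rhob|_{G_{K_v}}\to\rhob|_{G_{K_v}}\otimes\omega$. In that case $v\nmid p$, and $\omega^2\ne1$ on $G_{K_v}$. So the map is not bijective, and $\rhob|_{G_{K_v}}$ has a subcharacter $\eta$ with quotient $\eta\omega$. It is split, because $H^1(K_v,\omega^{-1})=0$.

After twisting, we may assume that $\rhob$ is unramified at $v$. Then so is $\psi$, since $Nv\not\equiv1\pmod p$. By Lemma~\ref{st}, $R_v$ has two components, the unramified one and the Steinberg one. Both are formally smooth and stable under conjugation.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{C}]
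Let $\Lambda$ be a component of $\Lambda^{\rm univ}$, so that $d=d(\Lambda)=1+2[K:\QQ]\ge3$. By Corollary~\ref{lower} and Allen's theorem, every minimal prime of $R_\Lambda$ is a minimal prime of $R_S$. The local ring at such a prime is a field of characteristic $0$. So $R_\Lambda$ has dimension $d$, and it is generically smooth by Lemma~\ref{jac}(3). By Theorem~\ref{B}, for almost all $\q$, each $R^\q_\Lambda$ is a good complete intersection of dimension $d$ in which $w\ne0$.

If $\q$ is nice, then $\Spec R_{S\cup\{\q\}}$ is the union of $\Spec R_S$ and the irreducible sets $\Spec R^\q_\Lambda$. It remains to see that the latter are distinct. The intersection of two different components of $\Lambda^{\rm univ}$ is a local condition $\Lambda'$ with $d(\Lambda')<d$. By Corollary~\ref{finite}, for almost all $\q$, the closure of $\Spec R^\q_{\Lambda'}\setminus V(w)$ has dimension less than $d$. So it cannot contain any $\Spec R^\q_\Lambda$.
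\end{proof}

Now let $K=\QQ$, where every odd irreducible $\rhob$ is modular \cite{KW}. Consider all newforms of weight at least $2$ which lift $\rhob$ and whose level is divisible by $\ell$ and supported on $S\cup\{\ell\}$. Let $\TT^{\ell\text{-new}}_{\rhob}$ be the completed $W$-algebra generated by the operators $T_q$ and $S_q$, for $q\notin S\cup\{\ell\}$, acting on these forms.

\begin{cor}\label{hecke}
For almost all nice primes $\ell$, the algebra $\TT^{\ell\text{\rm-new}}_{\rhob}$ has exactly $2^k$ irreducible components. Each is a normal complete intersection of dimension $4$ with reduced special fibre. If $k=0$, for instance if $S=\{p,\infty\}$, then $\TT^{\ell\text{\rm-new}}_{\rhob}$ is a normal domain.
\end{cor}
\begin{proof}
No prime in $S\cup\{\ell\}$ is congruent to $1$ modulo $p$. So the deformation ring with free determinant is $R_{S\cup\{\ell\}}[[t]]$. The Hecke algebra is its reduced quotient defined by the Zariski closure of the modular points which are ramified at $\ell$. By the density of modular points, this closure is the union of the components not contained in $V(w)$. The corollary now follows from Theorem~\ref{C} and Lemma~\ref{localcomp}.
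\end{proof}

\begin{thebibliography}{99}

\bibitem{Al} P. B. Allen, \emph{On automorphic points in polarized deformation rings}, Amer. J. Math. 141 (2019); arXiv:1601.03752.

\bibitem{Bo} G. B\"ockle, \emph{A local-to-global principle for deformations of Galois representations}, J. Reine Angew. Math. 509 (1999).

\bibitem{Bo4} G. B\"ockle, \emph{On the density of modular points in universal deformation spaces}, Amer. J. Math. 123 (2001).

\bibitem{BGKK} G. B\"ockle, D.-A. Guiraud, S. Kalyanswamy, C. Khare, \emph{Wieferich primes and a mod $p$ Leopoldt conjecture}, arXiv:1805.00131.

\bibitem{BIP} G. B\"ockle, A. Iyengar, V. Pa\v sk\=unas, \emph{On local Galois deformation rings}, Forum Math. Pi 11 (2023); arXiv:2110.01638.

\bibitem{Bos2} N. Boston, appendix to B. Mazur and A. Wiles, \emph{On $p$-adic analytic families of Galois representations}, Compositio Math. 59 (1986).

\bibitem{Bos} N. Boston, \emph{Families of Galois representations---increasing the ramification}, Duke Math. J. 66 (1992).

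\bibitem{CPS} E. Cline, B. Parshall, L. Scott, \emph{Cohomology of finite groups of Lie type, I}, Publ. Math. IH\'ES 45 (1975).

\bibitem{D} S. V. Deo, \emph{Effect of increasing the ramification on pseudo-deformation rings}, J. Th\'eor. Nombres Bordeaux 34 (2022). We use the numbering of the arXiv version.

\bibitem{D2} S. V. Deo, \emph{On density of modular points in pseudo-deformation rings}, arXiv:2105.05823.

\bibitem{FKR} N. Fakhruddin, C. Khare, R. Ramakrishna, \emph{Quantitative level lowering for Galois representations}, arXiv:1910.07319.

\bibitem{Fl} H. Flenner, \emph{Die S\"atze von Bertini f\"ur lokale Ringe}, Math. Ann. 229 (1977).

\bibitem{Go} F. Q. Gouv\^ea, \emph{Deformations of Galois representations}, in Arithmetic algebraic geometry (Park City, 1999), Amer. Math. Soc., 2001.

\bibitem{GM} F. Q. Gouv\^ea, B. Mazur, \emph{On the density of modular representations}, in Computational perspectives on number theory, Amer. Math. Soc., 1998.

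\bibitem{KLR} C. Khare, M. Larsen, R. Ramakrishna, \emph{Constructing semisimple $p$-adic Galois representations with prescribed properties}, Amer. J. Math. 127 (2005).

\bibitem{KR} C. Khare, R. Ramakrishna, \emph{Finiteness of Selmer groups and deformation rings}, Invent. Math. 154 (2003).

\bibitem{KW} C. Khare, J.-P. Wintenberger, \emph{Serre's modularity conjecture, I and II}, Invent. Math. 178 (2009).

\bibitem{Ki} M. Kisin, \emph{Modularity of $2$-dimensional Galois representations}, in Current developments in mathematics 2005, Int. Press, 2007.

\bibitem{Man} J. Manoharmayum, \emph{A structure theorem for subgroups of $GL_n$ over complete local Noetherian rings with large residual image}, Proc. Amer. Math. Soc. 143 (2015); arXiv:1304.1196.

\bibitem{Mat} H. Matsumura, \emph{Commutative ring theory}, Cambridge Univ. Press, 1986.

\bibitem{M} B. Mazur, \emph{Deforming Galois representations}, in Galois groups over $\QQ$, Springer, 1989.

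\bibitem{NSW} J. Neukirch, A. Schmidt, K. Wingberg, \emph{Cohomology of number fields}, 2nd ed., Springer, 2008.

\bibitem{OS} T. Ochiai, K. Shimomoto, \emph{Bertini theorem for normality on local rings in mixed characteristic (applications to characteristic ideals)}, Nagoya Math. J. 218 (2015).

\bibitem{P} B. Poonen, \emph{Bertini theorems over finite fields}, Ann. of Math. 160 (2004).

\bibitem{Ra} R. Ramakrishna, \emph{Deforming Galois representations and the conjectures of Serre and Fontaine--Mazur}, Ann. of Math. 156 (2002).

\bibitem{Sh} J. Shotton, \emph{The Breuil--M\'ezard conjecture when $l\ne p$}, Duke Math. J. 167 (2018).

\bibitem{We} T. Weston, \emph{Unobstructed modular deformation problems}, Amer. J. Math. 126 (2004).

\bibitem{Z} X. Zhang, \emph{Modular points and dimensions of Eisenstein deformation spaces}, arXiv:2512.21249.

\end{thebibliography}

\end{document}
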